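\documentclass[12pt]{article}

\usepackage[margin=3cm]{geometry}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\inv}{^{-1}}
\newcommand{\la}{\left\langle}
\newcommand{\ra}{\right\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}

\theoremstyle{definition}
\newtheorem{qu}[thm]{Question}
\newtheorem{df}[thm]{Definition}
\newtheorem*{rmq}{Remark}

\title{On generic pairs and ample generics in Polish groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

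\maketitle

\begin{abstract}
We prove that a Polish group has ample generics as soon as it has a comeager diagonal conjugacy class of pairs. More precisely, if $(g,h)$ is a generic pair, then $(h,ghg\inv,\dots,g^{n-1}hg^{-(n-1)})$ is a generic $n$-tuple for every $n$. Generic pairs thus imply the small index property and automatic continuity. This encoding resembles the device by which two elements generate dense subgroups of full groups in \cite{LM16}. It applies to arbitrary continuous actions, and we extend it to the topometric groups of Ben Yaacov, Berenstein and Melleray. We also show that a dense conjugacy class of triples yields dense conjugacy classes in all dimensions. On the other hand, for every $d$ we build a Polish group in which locally generic $d$-tuples are dense while locally generic $(d+1)$-tuples are not.
\end{abstract}

\tableofcontents

\section{Introduction}

Many large groups of symmetries have a typical element, which is unique up to conjugacy. For instance, the permutations of $\N$ that have no infinite cycle and infinitely many cycles of each finite length form a single conjugacy class, and this class is comeager in the group $\mathfrak S_\infty$ of all permutations of $\N$. One can ask for the same phenomenon with several elements at once. A Polish group $G$ acts on $G^n$ by
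$$g\cdot(h_1,\dots,h_n)=(gh_1g\inv,\dots,gh_ng\inv),$$
and an $n$-tuple is called \textbf{generic} if its orbit is comeager. The group $G$ has \textbf{ample generics} if it has generic $n$-tuples for every $n\geq 1$.

This notion comes from the work of Hodges, Hodkinson, Lascar and Shelah on the small index property \cite{HHLS93}, and was developed for general Polish groups by Kechris and Rosendal. It is one of the main tools for recovering the topology of a group from its algebraic structure (see \cite{RS24} for a recent account of that subject).

\begin{thm}[{Kechris--Rosendal \cite[Sec. 6]{KR07}}]\label{KR}
Let $G$ be a Polish group with ample generics. Then every subgroup of $G$ of index less than $2^{\aleph_0}$ is open, every homomorphism from $G$ to a separable topological group is continuous, and $G$ is not the union of an increasing sequence of non-open subgroups.
\end{thm}

Examples include $\mathfrak S_\infty$, the automorphism group of the random graph \cite{HHLS93}, the homeomorphism group of the Cantor space \cite{Kwi12}, and some connected groups \cite{KLM15,Mal16}. In each case one has to deal with tuples of every length. The proof of Theorem \ref{KR} also needs all of them, since it adds coordinates one at a time along an infinite tree. And it is well known that generic elements alone do not give ample generics.

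\begin{thm}[{Truss \cite{Tru92}, Hodkinson, see \cite{Tru07}}]\label{hodkinson}
The group $\Aut(\Q,<)$ has a generic element, but no generic pair.
\end{thm}

Further groups with this behavior were found by Kwiatkowska and Malicki \cite{KM20}. In all the examples we know of, genericity either fails by dimension two or never fails. This leads to the following problem, which appears for automorphism groups of countable structures among the open questions of Siniora's thesis\footnote{This attribution is from memory, and the question may well have been asked earlier.} \cite{Sin17}.

\begin{qu}\label{mainqu}
Is there a Polish group which has generic pairs, but does not have ample generics? More generally, for which $n$ is there a Polish group with generic $n$-tuples and no generic $(n+1)$-tuples?
\end{qu}

This article answers Question \ref{mainqu}. The theme of replacing many elements by few comes from another problem, namely the computation of the topological rank of full groups. To generate a dense subgroup of the full group of an aperiodic hyperfinite equivalence relation, Le Maître \cite[Sec. 4]{LM16}, following Matui \cite{Mat13}, gives different jobs to two elements $T$ and $U$. The element $U$ stores the information, and $T$ moves it around, so that the conjugates $T^jUT^{-j}$ play the role of as many generators as one needs \cite[Lem. 4.3]{LM16}. He then combines this with a Baire category argument, in which $T$ is first put in a convenient position by a conjugation \cite[Prop. 5.1]{LM16}. For general full groups, the cost limits what two elements can do. We will see that there is no such limit when the goal is to produce generic tuples.

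\subsection{From pairs to tuples}

Our main result is the following.

\begin{thm}\label{main}
Let $G$ be a Polish group, and suppose that $(g,h)\in G^2$ is a generic pair. Then for every $n\geq 1$, the tuple
$$(h,\;ghg\inv,\;\dots,\;g^{n-1}hg^{-(n-1)})$$
is generic. In particular, $G$ has ample generics iff it has a generic pair.
\end{thm}

So for a given Polish group, the set of $n\geq1$ for which generic $n$-tuples exist is empty, or is $\{1\}$, or contains all positive integers. By Theorem \ref{hodkinson}, pairs cannot be replaced by single elements. Together with Theorem \ref{KR}, we obtain the following.

\begin{cor}
A Polish group with a generic pair satisfies all the conclusions of Theorem \ref{KR}. In particular, it has the small index property and the automatic continuity property.
\end{cor}

The proof never uses that $h$ is a group element, and we actually establish a statement about actions (cf. Theorem \ref{encode}).

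\begin{thm}\label{actions}
Let a Polish group $G$ act continuously on a Polish space $X$, and on itself by conjugation. If the diagonal action on $G\times X$ has a comeager orbit, then so does the diagonal action on $X^n$ for every $n\geq 1$.
\end{thm}

Using the conjugates of one element by the powers of another is of course an old idea. It underlies the two-generator embedding theorems of \cite{HNN49} and \cite{NN59}, as well as the cyclically dense conjugacy classes of \cite{KR07}. What is new here is that the resulting word map sends generic points to generic points. The category-preserving maps of Melleray and Tsankov \cite{MT13} are the natural framework for such a statement, and the same property has recently been studied for power maps by Carroy and Melleray \cite{CM26}. We are not aware of any earlier result which passes from generic $n$-tuples to generic $(n+1)$-tuples in a general Polish group.

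\subsection{Generics for a finer metric}

Groups such as $\Aut(X,\mu)$ or the unitary group of $\ell^2$ have meager conjugacy classes, but they carry a finer bi-invariant metric for which generic tuples exist up to an arbitrarily small error. Ben Yaacov, Berenstein and Melleray \cite{BBM13} developed a theory of ample generics in this setting, and used it to prove automatic continuity for $\Aut(X,\mu)$. Here again, pairs suffice (the definitions are in Section \ref{sectopo}).

\begin{thm}\label{topointro}
A Polish topometric group which has a metrically generic pair has metrically generic $n$-tuples for every $n\geq1$.
\end{thm}

\subsection{Dense classes and local generics}

An orbit is comeager iff it is both dense and non-meager, so it is natural to look at these two conditions separately. For the first one, we get a collapse from dimension three on (Proposition \ref{dense}).

\begin{thm}
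Let $G$ be a Polish group. If $G^3$ has a dense diagonal conjugacy class, then so does $G^n$ for every $n\geq1$.
\end{thm}

For the second one, say that a tuple is \textbf{locally generic} if its orbit is non-meager. Our proof shows that a locally generic pair yields locally generic $n$-tuples for all $n$. However, the \emph{density} of locally generic tuples does not go up in dimension at any stage (Proposition \ref{golod}).

\begin{thm}
For every $d\geq 1$, there is a Polish group $G$ such that the locally generic tuples are dense in $G^d$, but not in $G^{d+1}$.
\end{thm}

\subsection{Notations and preliminaries}

Throughout, $G$ is a Polish group, and a \textbf{Polish $G$-space} is a nonempty Polish space with a continuous $G$-action. The group $G$ is a Polish $G$-space for the action by conjugation, and products always carry the diagonal action. A point of a Polish $G$-space is \textbf{generic} if its orbit is comeager, and \textbf{locally generic} if its orbit is non-meager. There is at most one comeager orbit.

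A set $A$ is \textbf{comeager in} an open set $Z$ if $Z\setminus A$ is meager. We will use the following standard facts, which can be found in \cite[Sec. 8 and 21]{Kec95}.
\begin{itemize}
\item Analytic sets have the Baire property. So a non-meager analytic set is comeager in some nonempty open set.
\item The preimage of a meager set under a continuous open map, such as a coordinate projection, is meager.
\end{itemize}

Given a Polish $G$-space $X$ and $n\geq1$, we define $\pi_n:G\times X\to X^n$ by
$$\pi_n(g,x)=(x,\;g\cdot x,\;\dots,\;g^{n-1}\cdot x).$$
This map is continuous. It is also equivariant, because $(kgk\inv)^i\cdot(k\cdot x)=k\cdot(g^i\cdot x)$, so it maps orbits onto orbits. For $z=(z_0,\dots,z_n)\in X^{n+1}$, we write
$$z^-=(z_0,\dots,z_{n-1})\quad\text{and}\quad z^+=(z_1,\dots,z_n).$$
Everything will rest on the following observation: for all $k\in G$ and $z\in X^{n+1}$,
\begin{equation}\label{shift}
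k\cdot z^-=z^+\iff z=\pi_{n+1}(k,z_0).
\end{equation}

\section{Orbits and Baire category}

The two lemmas in this section are well known, and we include their short proofs. The first one is a weak form of Effros' theorem \cite{Eff65}.

\begin{lem}\label{effros}
Let $x$ be a locally generic point of a Polish $G$-space.
\begin{enumerate}[(1)]
\item For every neighborhood $V$ of the identity in $G$, the set $V\cdot x$ is comeager in some open neighborhood of $x$.
\item If the orbit of $x$ is dense, then $x$ is generic.
\end{enumerate}
\end{lem}
\begin{proof}
Let $U$ be an open neighborhood of the identity such that $U\inv U\subseteq V$. Countably many translates of the analytic set $U\cdot x$ cover $G\cdot x$, so $U\cdot x$ is non-meager, hence comeager in a nonempty open set $Z$. Pick $u\in U$ such that $u\cdot x\in Z$. Then $u\inv U\cdot x$ is contained in $V\cdot x$ and is comeager in $u\inv\cdot Z$, which contains $x$. This proves (1).

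In particular, $G\cdot x$ is comeager in an open neighborhood $Z'$ of $x$, hence in every translate of $Z'$. Countably many of these translates cover the open set $G\cdot Z'$, so $G\cdot x$ is comeager in $G\cdot Z'$. If the orbit of $x$ is dense, then so is $G\cdot Z'$, which proves (2).
\end{proof}

The second one is a form of Dougherty's criterion for a map to preserve category (cf. \cite[App. A]{MT13}).

\begin{lem}\label{category}
Let $f:Y\to Y'$ be a continuous map between Polish spaces, and let $A\subseteq Y$ be non-meager. Suppose that $f(\Omega)$ is somewhere dense whenever $\Omega$ is an open set which meets $A$. Then $f(A)$ is non-meager.
\end{lem}
\begin{proof}
Let $F\subseteq Y'$ be closed and nowhere dense. By assumption, the interior of the closed set $f\inv(F)$ does not meet $A$. So $A\cap f\inv(F)$ is contained in the boundary of $f\inv(F)$, and is thus nowhere dense. If countably many such sets $F$ covered $f(A)$, then $A$ would be meager.
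\end{proof}

\section{Encoding generic tuples in pairs}

In this section we fix a Polish $G$-space $X$ and prove the following theorem. It contains Theorem \ref{actions}, and Theorem \ref{main} is the case $X=G$.

\begin{thm}\label{encode}
Let $(g,x)\in G\times X$ and $n\geq 1$.
\begin{enumerate}[(I)]
\item If $(g,x)$ is locally generic, then $\pi_n(g,x)$ is locally generic.
\item If $(g,x)$ is generic, then $\pi_n(g,x)$ is generic.
\end{enumerate}
\end{thm}

\begin{proof}[Sketch of the argument]
Suppose that $X^n$ has a comeager orbit. For a typical $z\in X^{n+1}$, both $z^-$ and $z^+$ belong to this orbit, so some $k\in G$ sends $z^-$ to $z^+$. By (\ref{shift}), the whole tuple $z$ is then encoded by the pair $(k,z_0)$.

This is not enough, because the pairs obtained in this way could form a meager set and miss the orbit of $(g,x)$. We rule this out by showing that a small perturbation of $z$ can be encoded by a small perturbation of $(k,z_0)$. The point is that $z^-$ and $z^+$ can be corrected separately, by multiplying $k$ on the right and on the left.
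\end{proof}

Here is the precise statement.

\begin{lem}\label{key}
Let $(g,x)\in G\times X$ be such that $\pi_n(g,x)$ is locally generic. Then for every neighborhood $\Omega$ of $(g,x)$, the set $\pi_{n+1}(\Omega)$ is comeager in some open neighborhood of $\pi_{n+1}(g,x)$.
\end{lem}
\begin{proof}
Let $a=\pi_n(g,x)$ and $c=\pi_{n+1}(g,x)$, so that $c^-=a$ and $c^+=g\cdot a$. Both $a$ and $g\cdot a$ are locally generic. Choose a neighborhood $U$ of the identity in $G$ and an open neighborhood $N$ of $x$ such that
$$(UgU\inv)\times N\subseteq\Omega.$$
By Lemma \ref{effros}, there are open sets $Z^-\ni a$ and $Z^+\ni g\cdot a$ such that $U\cdot a$ is comeager in $Z^-$ and $Ug\cdot a$ is comeager in $Z^+$. The set
$$Z=\{z\in X^{n+1}: z_0\in N,\ z^-\in Z^-\text{ and }z^+\in Z^+\}$$
is an open neighborhood of $c$.

The maps $z\mapsto z^-$ and $z\mapsto z^+$ are coordinate projections. So for all $z\in Z$ outside of a meager set, there are $u,v\in U$ such that
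$$z^-=u\cdot a\quad\text{and}\quad z^+=vg\cdot a.$$
For such a $z$, put $k=vgu\inv$. Then $k\cdot z^-=z^+$, so that $z=\pi_{n+1}(k,z_0)$ by (\ref{shift}). Since $(k,z_0)\in (UgU\inv)\times N$, we conclude that $z\in\pi_{n+1}(\Omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{encode}]
Let $O$ be the orbit of $(g,x)$. The orbit of $\pi_n(g,x)$ is then $\pi_n(O)$.

We prove (I) by induction on $n$, assuming that $O$ is non-meager. The map $\pi_1$ is the projection onto $X$, which is open, so $\pi_1(O)$ is non-meager by Lemma \ref{category}. Now suppose that $\pi_n(O)$ is non-meager. Then Lemma \ref{key} applies at every point of $O$, so $\pi_{n+1}(\Omega)$ is somewhere dense for every open set $\Omega$ which meets $O$. By Lemma \ref{category}, the orbit $\pi_{n+1}(O)$ is non-meager.

We now prove (II), again by induction, assuming that $O$ is comeager. By (I) and Lemma \ref{effros}, we only have to see that $\pi_n(O)$ is dense. As $O$ is dense and $\pi_n$ is continuous, it is enough to check that $\pi_n$ has dense image. This is clear for $n=1$. Suppose that $\pi_n(O)$ is comeager. Then for comeager many $z\in X^{n+1}$, both $z^-$ and $z^+$ lie in the orbit $\pi_n(O)$. By (\ref{shift}), every such $z$ is in the image of $\pi_{n+1}$, which is therefore dense.
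\end{proof}

\section{Consequences}

\subsection{Amalgamation of partial automorphisms}

Let $\mathcal K$ be a Fraïssé class with limit $M$. Denote by $\mathcal K^n_p$ the class of systems $(A,p_1,\dots,p_n)$, where $A\in\mathcal K$ and each $p_i$ is an isomorphism between two substructures of $A$ belonging to $\mathcal K$. Kechris and Rosendal \cite[Thm. 6.2]{KR07}, building on work of Truss \cite{Tru92} and Ivanov \cite{Iva99}, showed that $\Aut(M)$ has a generic $n$-tuple iff $\mathcal K^n_p$ has the joint embedding property and the weak amalgamation property. Theorem \ref{main} thus has the following combinatorial translation.

\begin{cor}
If $\mathcal K^2_p$ has the joint embedding property and the weak amalgamation property, then so does $\mathcal K^n_p$ for every $n\geq 1$.
\end{cor}

\subsection{Generic representations of free products}

For a countable group $\Gamma$, the set $\Hom(\Gamma,G)$ is a closed invariant subset of $G^\Gamma$, hence a Polish $G$-space. We say that $\Gamma$ has a \textbf{generic representation} in $G$ if this space has a generic point. Note that $\Hom(\Gamma*\Lambda,G)=\Hom(\Gamma,G)\times\Hom(\Lambda,G)$ and $\Hom(\Z,G)=G$. Applying Theorem \ref{actions} to $X=\Hom(\Gamma,G)$, we get the following.

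\begin{cor}
If $\Z*\Gamma$ has a generic representation in $G$, then so does every free product of finitely many copies of $\Gamma$.
\end{cor}

\subsection{The subgroup generated by a generic pair}

By Theorem \ref{main}, the subgroup generated by a generic pair contains generic tuples of every length. Any property of this subgroup which passes to subgroups is then shared by generic tuples. For instance, if a generic pair generates a relatively compact subgroup, then so does every generic tuple. We can also identify the subgroup itself.

\begin{cor}
In a non-trivial Polish group, every generic pair freely generates a free group.
\end{cor}
\begin{proof}
The group $G$ is non-trivial and has a dense conjugacy class, so it is not discrete. It thus has no isolated point, and the entries of a generic $n$-tuple $(h_1,\dots,h_n)$, which exists by Theorem \ref{main}, are distinct. Permuting the coordinates of $G^n$ preserves the unique comeager orbit. So the subgroup of elements of $G$ which normalize the set $\{h_1,\dots,h_n\}$ surjects onto $\mathfrak S_n$.

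Let $w$ be a non-trivial element of $\mathbb F_2$. By residual finiteness, $w$ is not a law in $\mathfrak S_n$ for $n$ large enough, so it is not a law in $G$. The set $\{(g,h)\in G^2:w(g,h)\neq1\}$ is then nonempty, open and invariant, so it contains every dense orbit.
\end{proof}

\section{A finer metric}\label{sectopo}

Following \cite{BBM13}, a \textbf{Polish topometric group} is a Polish group $G$ together with a bi-invariant metric $\partial$ which refines the topology of $G$ and is lower semicontinuous. All topological terms below refer to the Polish topology. We endow $G^n$ with the maximum of the distances between coordinates, still denoted by $\partial$, and for $A\subseteq G^n$ we put
$$A_\epsilon=\{z\in G^n:\partial(z,A)<\epsilon\}.$$

\begin{df}
A tuple $a\in G^n$ is \textbf{metrically generic} if $(G\cdot a)_\epsilon$ is comeager for every $\epsilon>0$.
\end{df}

Ample generics in the sense of \cite{BBM13} means that metrically generic $n$-tuples exist for all $n$. One could let the tuple depend on $\epsilon$ without changing this notion: if $(G\cdot a_j)_{1/j}$ is comeager for all $j\geq1$, then any point in the intersection of these sets is metrically generic. When $\partial$ is the discrete metric, we recover the usual generic tuples.

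Let $B_\epsilon=\{(1,\dots,1)\}_\epsilon$. By bi-invariance, $B_\epsilon$ is invariant under conjugation, and $A_\epsilon=AB_\epsilon$, where the product is taken in the group $G^n$. It follows that $A_\epsilon$ is open when $A$ is open. Moreover $B_\epsilon$ is $F_\sigma$ by lower semicontinuity, so $A_\epsilon$ is analytic when $A$ is analytic.

\subsection{A criterion for metric genericity}

The next lemma is a variant of the topometric Effros theorem of Ben Yaacov and Melleray \cite{BM15}. We prove the form that we need.

\begin{lem}\label{criterion}
A tuple $a\in G^n$ is metrically generic iff the following two conditions hold for every $\epsilon>0$.
\begin{enumerate}[(i)]
\item The set $(G\cdot a)_\epsilon$ is dense.
\item For every neighborhood $V$ of the identity, $(V\cdot a)_\epsilon$ is dense in some open neighborhood of $a$.
\end{enumerate}
Moreover, in this case one can replace ``dense'' by ``comeager'' in (ii).
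\end{lem}
\begin{proof}
Suppose that $a$ is metrically generic, so that (i) holds. Let $U$ be an open neighborhood of the identity such that $U\inv U\subseteq V$. Countably many translates of the analytic set $(U\cdot a)_{\epsilon/2}$ under the action cover $(G\cdot a)_{\epsilon/2}$, so $(U\cdot a)_{\epsilon/2}$ is comeager in a nonempty open set $Z$. In particular it meets $Z$, and we find $u\in U$ and $b\in B_{\epsilon/2}$ such that $u\cdot a\in Zb$. Now $(U\cdot a)_\epsilon$ contains $(U\cdot a)_{\epsilon/2}\,b$, so it is comeager in the open set $Zb$. Acting by $u\inv$, we see that $(V\cdot a)_\epsilon$ is comeager in an open neighborhood of $a$.

For the converse, fix $\epsilon>0$. We use the Banach--Mazur game, in which players I and II alternately choose nonempty open sets $Z_0\supseteq W_0\supseteq Z_1\supseteq W_1\supseteq\cdots$. A set is comeager as soon as player II has a strategy which forces $\bigcap_j W_j$ to be contained in it \cite[Thm. 8.33]{Kec95}. Fix compatible complete metrics on $G$ and $G^n$, and positive numbers $\delta_j$ such that $\delta=\sum_{j\geq0}\delta_j<\epsilon$.

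Player II will keep track of elements $g_j\in G$ and $b_j\in G^n$ such that
$$p_j=(g_j\cdot a)b_j\in Z_j.$$
By (i), she can find $g_0\in G$ and $b_0\in B_{\delta_0}$ with this property. Given $g_j$ and $b_j$, she chooses a neighborhood $V_j$ of the identity such that $g_jV_j$ has diameter less than $2^{-j}$. Take the set $(V_j\cdot a)_{\delta_{j+1}}$, act on it by $g_j$ and multiply it on the right by $b_j$. By (ii), the resulting set
$$(g_jV_j\cdot a)\,B_{\delta_{j+1}}\,b_j$$
is dense in an open neighborhood $W_j$ of $p_j$. She shrinks $W_j$ so that it has diameter less than $2^{-j}$ and its closure is contained in $Z_j$, and plays it. Whatever the answer $Z_{j+1}\subseteq W_j$ is, she can pick $g_{j+1}\in g_jV_j$ and $b_{j+1}\in B_{\delta_{j+1}}b_j$ such that $p_{j+1}\in Z_{j+1}$.

At the end of the game, $(g_j)$ converges to some $g\in G$, and $(p_j)$ converges to the unique point $p$ of $\bigcap_jW_j$. So $b_j=(g_j\cdot a)\inv p_j$ converges to $(g\cdot a)\inv p$. We have $\partial(b_j,1)\leq\delta$ for all $j$, so lower semicontinuity gives $\partial(p,g\cdot a)\leq\delta<\epsilon$. Hence $(G\cdot a)_\epsilon$ is comeager.
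\end{proof}

\subsection{From metrically generic pairs to tuples}

We now prove Theorem \ref{topointro} in the following more precise form, where the maps $\pi_n$ are those associated with $X=G$.

\begin{thm}\label{topo}
Let $(g,h)$ be a metrically generic pair in a Polish topometric group. Then $\pi_n(g,h)$ is metrically generic for every $n\geq1$.
\end{thm}
\begin{proof}
The projection $\pi_1$ is open, surjective and $1$-Lipschitz, so conditions (i) and (ii) of Lemma \ref{criterion} pass from $(g,h)$ to $\pi_1(g,h)$. Suppose that $a=\pi_n(g,h)$ is metrically generic, and let us check these two conditions for $c=\pi_{n+1}(g,h)$. The entries of $\pi_{n+1}$ are words of length at most $2n+1$, so by bi-invariance $\pi_{n+1}$ is $(2n+1)$-Lipschitz for $\partial$. Fix $\epsilon>0$.

\begin{claim}
Let $H\subseteq G$, and let $\Omega\subseteq G^2$ be an open set in which $(H\cdot(g,h))_\epsilon$ is dense. Let $z\in G^{n+1}$ and $u,v\in G$ satisfy
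$$\partial(z^-,u\cdot a)<\epsilon,\qquad\partial(z^+,vg\cdot a)<\epsilon\qquad\text{and}\qquad(vgu\inv,z_0)\in\Omega.$$
Then $z$ belongs to the closure of $(H\cdot c)_{(4n+1)\epsilon}$.
\end{claim}
\begin{proof}[Proof of the claim]
Let $k=vgu\inv$. Both $k\cdot z^-$ and $z^+$ are at distance less than $\epsilon$ from $vg\cdot a$, so $\partial(kz_ik\inv,z_{i+1})<2\epsilon$ for all $i<n$. Since conjugation by $k$ is an isometry, these errors add up to
$$\partial(\pi_{n+1}(k,z_0),z)<2n\epsilon.$$
Let $W$ be an open neighborhood of $z$. The set $\Omega\cap\pi_{n+1}\inv(W_{2n\epsilon})$ is open and contains $(k,z_0)$, so it contains a point $q$ of $(H\cdot(g,h))_\epsilon$. Then $\pi_{n+1}(q)$ belongs both to $W_{2n\epsilon}$ and to $(H\cdot c)_{(2n+1)\epsilon}$. Hence $W$ meets $(H\cdot c)_{(4n+1)\epsilon}$.
\end{proof}

For (i), we take $H=G$ and $\Omega=G^2$. For comeager many $z\in G^{n+1}$, both $z^-$ and $z^+$ belong to $(G\cdot a)_\epsilon$. The claim applies to each of these $z$, so $(G\cdot c)_{(4n+1)\epsilon}$ is dense.

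For (ii), let $V$ be a neighborhood of the identity. We take $H=V$, and use Lemma \ref{criterion} to find an open neighborhood $\Omega$ of $(g,h)$ in which $(V\cdot(g,h))_\epsilon$ is dense. Choose a neighborhood $U$ of the identity and an open neighborhood $N$ of $h$ such that $(UgU\inv)\times N\subseteq\Omega$. The tuples $a$ and $g\cdot a$ are metrically generic, so by the last part of Lemma \ref{criterion} there are open sets $Z^-\ni a$ and $Z^+\ni g\cdot a$ in which $(U\cdot a)_\epsilon$ and $(Ug\cdot a)_\epsilon$ are respectively comeager. Consider the open neighborhood
$$Z=\{z\in G^{n+1}:z_0\in N,\ z^-\in Z^-\text{ and }z^+\in Z^+\}$$
of $c$. For all $z\in Z$ outside of a meager set, the hypotheses of the claim hold for some $u,v\in U$. So $(V\cdot c)_{(4n+1)\epsilon}$ is dense in $Z$.

As $\epsilon$ was arbitrary, $c$ is metrically generic by Lemma \ref{criterion}.
\end{proof}

It is proved in \cite{BBM13} that if a Polish topometric group has ample generics, then every $\partial$-continuous homomorphism from it to a separable topological group is continuous. By Theorem \ref{topo}, one metrically generic pair is enough for this conclusion.

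\section{Weakening genericity}

\subsection{Dense conjugacy classes}

Lemma \ref{key} is not available when orbits are merely dense. With one more element at our disposal, we can avoid it by conjugating only once.

\begin{prop}\label{dense}
If $G^3$ has a dense orbit, then $G^n$ has a dense orbit for every $n\geq1$.
\end{prop}
\begin{proof}
Dense orbits project onto dense orbits. Since $2n>n+1$ for $n\geq 2$, it thus suffices to show that if $G^{n+1}$ has a dense orbit, then so does $G^{2n}$. Consider the continuous equivariant map
$$\psi:G\times G^n\to G^n\times G^n,\qquad\psi(g,a)=(a,g\cdot a).$$
Because $G^n$ has a dense orbit, any two nonempty open subsets of $G^n$ contain points of a common orbit. This means that $\psi$ has dense image. So $\psi$ maps any dense orbit of $G^{n+1}$ onto a dense orbit of $G^{2n}$.
\end{proof}

We do not know whether three can be replaced by two here.

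\begin{qu}
Is there a Polish group $G$ such that $G^2$ has a dense orbit, but $G^3$ does not?
\end{qu}

\subsection{Locally generic tuples}

We will use Golod's theorem \cite{Gol68}: for every $d\geq 1$, there is an infinite group generated by $d+1$ elements, all of whose $d$-generated subgroups are finite.

\begin{prop}\label{golod}
Let $\Gamma$ be such a group, let $K=\mathfrak S_\infty$, and let $G=K^\Gamma\rtimes\Gamma$, where $\Gamma$ is discrete and acts by $(\gamma\cdot f)(\delta)=f(\gamma\inv\delta)$. Then the locally generic tuples are dense in $G^d$, but not in $G^{d+1}$.
\end{prop}
\begin{proof}
For $\bar\gamma=(\gamma_1,\dots,\gamma_n)\in\Gamma^n$, let
$$X_{\bar\gamma}=\{(f_1\gamma_1,\dots,f_n\gamma_n):f_1,\dots,f_n\in K^\Gamma\}.$$
These clopen sets partition $G^n$ and are invariant under $K^\Gamma$. We first describe the $K^\Gamma$-orbits in $X_{\bar\gamma}$.

Consider the oriented graph with vertex set $\Gamma$ which has, for each $\delta\in\Gamma$ and each $i\leq n$, an edge $e$ from $s(e)=\gamma_i\inv\delta$ to $t(e)=\delta$. Its connected components are the right cosets of $\la\gamma_1,\dots,\gamma_n\ra$. Putting $f(e)=f_i(\delta)$, we identify $X_{\bar\gamma}$ with the space of labelings $f$ of the edges by elements of $K$. Conjugation by $k\in K^\Gamma$ then replaces $f(e)$ by
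$$k(t(e))\,f(e)\,k(s(e))\inv.$$
In particular, the action is the product of its restrictions to the connected components.

Fix a component $C$, a vertex $o\in C$ and a spanning tree of $C$, and let $E$ be the set of edges of $C$ which are not in the tree. Given a labeling $f$, there is a unique map $P:C\to K$ such that $P(o)=1$ and $P(t(e))=f(e)P(s(e))$ for every edge $e$ of the tree. For $e\in E$, put $\theta(e)=P(t(e))\inv f(e)P(s(e))$. The map $f\mapsto(P,\theta)$ is a homeomorphism from the space of labelings of $C$ onto $K^{C\setminus\{o\}}\times K^E$. In these coordinates, $k$ acts by
$$P(\delta)\mapsto k(\delta)P(\delta)k(o)\inv\quad\text{and}\quad\theta(e)\mapsto k(o)\theta(e)k(o)\inv.$$
So the orbits are the sets $K^{C\setminus\{o\}}\times O$, where $O$ is a diagonal conjugacy class of $K^E$.

Suppose that $n=d$. Then every component is finite, and so is $E$. Since $K$ has ample generics, each component has a comeager orbit of labelings. The product of these countably many orbits is a $K^\Gamma$-orbit which is comeager in $X_{\bar\gamma}$. As this holds for all $\bar\gamma\in\Gamma^d$, the locally generic tuples are dense in $G^d$.

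Now suppose that $n=d+1$ and that $\bar\gamma$ generates $\Gamma$, so that there is a single component. The element $\gamma_1$ has finite order and $\Gamma$ is infinite, so the graph contains infinitely many disjoint cycles, and $E$ is infinite.

We claim that no $\theta\in K^E$ is locally generic. Otherwise, let $V\leq K$ be the stabilizer of $0\in\N$. By Lemma \ref{effros}, the set $V\cdot\theta$ is dense in a nonempty basic open set $Z\subseteq K^E$. Pick a coordinate $e\in E$ on which $Z$ imposes no condition. Then the set $\{\theta'\in K^E:\theta'(e)(0)=0\}$ and its complement are open, $V$-invariant, and both meet $Z$. They must therefore both contain $V\cdot\theta$, a contradiction.

So all the $K^\Gamma$-orbits in $X_{\bar\gamma}$ are meager. The $G$-orbit of a point of $X_{\bar\gamma}$ is a union of countably many translates of its $K^\Gamma$-orbit, so it is meager as well. Hence the nonempty open set $X_{\bar\gamma}\subseteq G^{d+1}$ contains no locally generic tuple.
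\end{proof}

\begin{rmq}
The same description of the orbits shows that part (I) of Theorem \ref{encode} does not lead to automatic continuity. Let $G=(\Z/2\Z)^{\mathbb F_2}\rtimes\mathbb F_2$, and let $\bar\gamma$ be a basis of $\mathbb F_2$. The graph above is then a tree, so the open set $X_{\bar\gamma}$ is contained in a single orbit, and $G$ has locally generic tuples of every length. However, $(\Z/2\Z)^{\mathbb F_2}$ has a non-open subgroup of index two, for instance the kernel of the limit along a non-principal ultrafilter. The action of $G$ on the countably many cosets of this subgroup gives a discontinuous homomorphism $G\to\mathfrak S_\infty$.
\end{rmq}

\end{document}
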